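\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\co}{{\mathcal O}}
\newcommand{\ck}{{\mathcal K}}
\newcommand{\ct}{{\mathcal T}}
\newcommand{\B}{\bm{B}}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\norm#1{\left\Vert#1\right\Vert}

\begin{document}

\title[The Bergman projection on convex domains]{Sobolev mapping of the Bergman projection on convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bergman projection of every smoothly bounded convex domain in $\C^2$ is shown to preserve all $L^p$ Sobolev spaces, $1<p<\infty$, with no finite type hypothesis. The same statement is false in $\C^3$. In $\C^n$ it holds for $p$ in an interval around $2$ that depends only on $n$, and no exponent $p\ne2$ serves in every dimension.
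\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

For a domain $\Omega\subset\C^n$, $1<p<\infty$, and an integer $k\ge0$, write $L^p_k(\Omega)$ for the space of functions whose derivatives of order at most $k$ lie in $L^p(\Omega)$. Let $\B=\B_\Omega$ be the orthogonal projection of $L^2(\Omega)$ onto $A^2(\Omega)=\co(\Omega)\cap L^2(\Omega)$, and let $B_\Omega(z,w)$ be its kernel.

Two general theorems describe $\B$ on a smoothly bounded convex domain. Boas and Straube \cite{BoaStr91} proved that it is always bounded on $L^2_k$. McNeal and Stein \cite{McNSte94} proved that it is bounded on $L^p_k$, for all $p$, when the boundary has finite type. The second theorem rests on pointwise kernel estimates \cite{McNeal94}, as do the results of \cite{ChaDup06,McNeal89,NRSW89,PhoSte77}, and such estimates are not available at points of infinite type. This paper concerns what happens for $p\neq2$ when finite type is dropped.

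In two variables nothing is lost.

\begin{theorem}\label{T:C2}
Let $\Omega\subset\C^2$ be a bounded convex domain and $1<p<\infty$.
\begin{itemize}
\item[(1)] If $b\Omega$ is $C^1$, then $\B$ is bounded on $L^p(\Omega)$. So is the operator with kernel $|B_\Omega(z,w)|$.
\item[(2)] If $b\Omega$ is $C^\infty$, then $\B$ is bounded on $L^p_k(\Omega)$ for every $k$.
\end{itemize}
\end{theorem}

In any dimension an interval of exponents survives, without any smoothness. Recall that a domain is \emph{$\C$-convex} if its nonempty intersections with complex lines are connected and simply connected.

\begin{theorem}\label{T:Cn}
Let $\Omega\subset\C^n$ be a bounded domain.
\begin{itemize}
\item[(1)] If $\Omega$ is convex and $\big|\frac1p-\frac12\big|<\frac1{4n}$, or if $\Omega$ is $\C$-convex and $\big|\frac1p-\frac12\big|<\frac1{8n}$, then $\B$ is bounded on $L^p(\Omega)$. Its norm has a bound depending only on $n$ and $p$.
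\item[(2)] If $\Omega$ is convex with $C^\infty$ boundary and $\big|\frac1p-\frac12\big|<\frac1{4n}$, then $\B$ is bounded on $L^p_k(\Omega)$ for every $k$.
\end{itemize}
\end{theorem}

Neither the dimension nor the differentiability hypothesis in Theorem \ref{T:C2} can be removed, and the intervals in Theorem \ref{T:Cn} must shrink as $n$ grows.

\begin{theorem}\label{T:Irr}
The projection $\B$ is unbounded on $L^p(\Omega)$
\begin{itemize}
\item[(1)] for a bounded convex domain $\Omega\subset\C^2$ and all large $p$;
\item[(2)] for a smoothly bounded convex domain in each $\C^n$, $n\ge3$, and all large $p$;
\item[(3)] for a smoothly bounded convex domain in each $\C^n$ and all $p$ with $\big|\frac1p-\frac12\big|\ge \frac{C}{\sqrt n}$, where $C$ is an absolute constant;
\item[(4)] for a bounded $\C$-convex domain in each $\C^n$, $n\ge2$, and all $p$ with $\big|\frac1p-\frac12\big|\ge\frac1{2n}$.
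\end{itemize}
\end{theorem}

Thus $1/n$ is the exact order of the interval for $\C$-convex domains. For convex domains the order lies between $1/n$ and $1/\sqrt n$; it is not determined here.

Edholm and McNeal \cite{EdhMcN20} found that on the Hartogs triangle the range of admissible $p$ shrinks when a derivative is added. Theorem \ref{T:Sobolev} shows that, apart from possible endpoints, this never happens on a smooth convex domain. They also point to the absence of a common explanation for the known cases of $L^p$ irregularity. For convex domains, both Theorem \ref{T:C2} and the counterexamples are read off from one source, the limits of $\Omega$ under affine rescaling.

These limits, introduced by Frankel \cite{Fra89}, are set up in Section \ref{S:Rescaling}. Section \ref{S:Irr} proves Theorem \ref{T:Irr}. It follows the scheme Barrett \cite{Bar92} used on worm domains, in which a zero of a Fourier transform obstructs estimates on a dilation invariant model. Section \ref{S:Near2} derives Theorem \ref{T:Cn}(1) from a weighted $L^2$ inequality of Berndtsson and Charpentier \cite{BerCha00}, by extrapolation in the spirit of Rubio de Francia \cite{Rub84}. Section \ref{S:C2} proves Theorem \ref{T:C2}(1). Two blow-ups, of the kind used in \cite{Sim97}, reduce it to a Liouville theorem in one variable. That theorem is proved with a maximum principle of the type Berndtsson \cite{Ber92} introduced for $\dbar$. Derivatives are added in Section \ref{S:Sobolev}.

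Several earlier results are close to these. B\'ekoll\'e and Bonami \cite{BekBon95} proved $L^p$ irregularity on the Lie ball, a nonsmooth convex domain in $\C^n$, $n\ge3$. The exponents of Theorem \ref{T:Cn} match those that B.-Y. Chen's theorem \cite{Chen17} gives for integrability of the single function $B_\Omega(\cdot,w)$, with $w$ fixed. Lanzani and Stein \cite{LanSte12} treated strongly pseudoconvex domains of class $C^2$, and Huo \cite{Huo18} certain Reinhardt domains. See \cite{Zey20} for a survey.

The notation $X\lesssim Y$ stands for $X\le CY$ with $C$ independent of the points, functions and indices under discussion, and $X\approx Y$ for the two-sided inequality. Lebesgue measure is written $dV$, and $|E|$ is the measure of $E$. All convex domains are assumed to contain no complex line.

\section{Affine rescaling}\label{S:Rescaling}

H\"ormander's estimate is used in the following form \cite{Dem82}. Let $\Omega$ be pseudoconvex, $\psi\in C^2(\Omega)$ plurisubharmonic, and $\beta$ a $\dbar$-closed $(0,1)$-form with $|\sum\beta_j\bar v_j|^2\le H\sum\psi_{j\bar k}v_j\bar v_k$ for all $v\in\C^n$. Then $\dbar u=\beta$ has a solution with
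\begin{equation}\label{E:Hor}
\int_\Omega|u|^2e^{-\psi}\,dV\le\int_\Omega He^{-\psi}\,dV .
\end{equation}

\subsection{Normalization}
Two facts about $\C$-convex domains are needed \cite[Section 2.3]{APS04}. Each point outside the domain lies on a complex hyperplane that misses the domain, and the image of the domain under a nonconstant complex affine function is simply connected. For $w\in\Omega$ let
\[
E_w=\{v\in\C^n: w+\lambda v\in\Omega\ \text{ for all }\lambda\in\C,\ |\lambda|\le1\}.
\]

\begin{lemma}\label{L:Normal}
Let $\Omega$ be convex, or bounded and $\C$-convex, and let $w\in\Omega$.
\begin{itemize}
\item[(1)] $E_w$ is convex. If $z\in w+\frac14E_w$, then $\frac12E_w\subset E_z\subset2E_w$.
\item[(2)] There are complex affine coordinates centered at $w$ in which
\begin{equation}\label{E:Normal}
\{|z_1|+\dots+|z_n|<1\}\subset\Omega\subset\{z_1\ne-1,\dots,z_n\ne-1\}.
\end{equation}
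\end{itemize}
\end{lemma}

\begin{proof}
Take $w=0$ and let $P$ be the compact set of linear forms that omit the value $-1$ on $\Omega$. Then $\Omega=\{z: l(z)\ne-1\text{ for all }l\in P\}$, so $E_0=\{v:|l(v)|<1\text{ for all }l\in P\}$ is convex. This gives $\frac12E_0\subset E_z$ for $z\in\frac12E_0$. If $z\in\frac14E_0$ it follows that $0\in z+\frac12E_z$, and the two points may be interchanged.

The set $P$ spans the dual space, since $\Omega$ contains no complex line. Use as coordinates $n$ elements of $P$ whose determinant has the largest modulus. By Cramer's rule, every $l\in P$ then has coefficients of modulus at most $1$. This gives \eqref{E:Normal}.
\end{proof}

Call $\Omega$ \emph{normalized} if \eqref{E:Normal} holds. Then $E_0$ lies in the unit polydisc and $|E_0|\approx1$. If $\Omega$ is also convex, then $\re z_j>-1$ on $\Omega$, because the image of $z_j$ is convex, contains the unit disc, and omits $-1$. A normalized convex domain satisfies
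\begin{equation}\label{E:Integrable}
\int_{\Omega\cap\{|z|<R\}}|E_z|^{-b}\,dV(z)\le C_nR^{2n},\qquad R\ge1,\quad 0\le b\le\frac1{4n}.
\end{equation}
Indeed, let $m$ be the Minkowski functional of $\Omega$. Convexity gives $E_z\supset(1-m(z))E_0$, so the integrand is $\lesssim(1-m)^{-1/2}$. The dilate of $\Omega\cap\{|z|<R\}$ by $1-t$ lies in $\{m<1-t\}$, so the part of $\Omega\cap\{|z|<R\}$ where $m\ge1-t$ has measure $\lesssim tR^{2n}$.

\subsection{Limits}
For convex domains, write $\Omega_j\to\Omega$ if their Minkowski functionals about a common interior point converge locally uniformly. Then $|E_z|$ converges locally uniformly on $\Omega$. Every sequence of normalized convex domains has a subsequence converging to a normalized domain. Conversely, if $\Omega_j\to\Omega$, the maps normalizing $\Omega_j$ at a fixed point of $\Omega$ are bounded, and so are their inverses. After passing to a subsequence, a convergent sequence may therefore be assumed normalized. Functions are extended by zero outside their domains.

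\begin{lemma}\label{L:Approx}
If $\Omega_j\to\Omega$ and $k\in A^2(\Omega)$, there are $k_j\in A^2(\Omega_j)$ with $k_j\to k$ in $L^2(\C^n)$.
\end{lemma}

\begin{proof}
Assume the domains are normalized. Let $\frac12<r<1\le R$, and let $\chi$ be a cutoff equal to $1$ for $|z|\le R$ and to $0$ for $|z|\ge2R$, with $|\nabla\chi|\lesssim1/R$. For large $j$, the function $k(rz)$ is holomorphic on $\Omega_j\cap\{|z|<3R\}$. The weight $\psi=\sum_iR^2|z_i+1+R|^{-2}$ is plurisubharmonic and lies between $0$ and $n$ on $\Omega_j$. Its complex Hessian is $\gtrsim R^{-2}$ where $|z|\le2R$. By \eqref{E:Hor}, there is $u_j$ such that $\chi(z)k(rz)-u_j$ is holomorphic on $\Omega_j$ and $\norm{u_j}_2\lesssim\norm{k}_{L^2(|z|>R/2)}$. Let $j\to\infty$, then $r\to1$ and $R\to\infty$.
\end{proof}

The norm of $\B_\Omega$ on $L^p$ is unchanged by complex affine maps. It is also lower semicontinuous.

\begin{corollary}\label{C:Semi}
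If $\Omega_j\to\Omega$ and $g\in C_c(\Omega)$, then $\B_{\Omega_j}g\to\B_\Omega g$ locally uniformly. Consequently
\[
\norm{\B_\Omega}_{L^p\to L^p}\le\liminf_{j\to\infty}\norm{\B_{\Omega_j}}_{L^p\to L^p}.
\]
\end{corollary}

\begin{proof}
A weak $L^2$ limit $f$ of $\B_{\Omega_j}g$ is holomorphic on $\Omega$, and $\langle f,k\rangle=\langle g,k\rangle$ for $k\in A^2(\Omega)$ by Lemma \ref{L:Approx}. So $f=\B_\Omega g$. The inequality follows from Fatou's lemma.
\end{proof}

\section{Irregularity}\label{S:Irr}

For $n\ge2$ and $0<\theta<\pi/2$, consider the convex cone
\[
\Gamma=\{(\zeta,z)\in\C\times\C^{n-1}:|z|<\re\zeta,\ |\arg\zeta|<\theta\}.
\]
Set $\omega(t)=\cos^{2n-2}t$ and $I(s)=\int_{-\theta}^\theta\omega(t)\cos(2st)\,dt$.

\begin{proposition}\label{P:Cone}
If $0<s<n$ and $I(s)=0$, then $\B_\Gamma$ is unbounded on $L^p$ whenever $\big|\frac1p-\frac12\big|\ge\frac s{2n}$.
\end{proposition}

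\begin{proof}
By duality and interpolation it suffices to take $p=2n/(n-s)$. Write $\zeta=e^w$ and $w=x+it$. On functions of $\zeta$ alone, Lebesgue measure on $\Gamma$ is a multiple of $e^{2nx}\omega(t)\,dx\,dt$ on the strip $S=\{|t|<\theta\}$. Put
\[
U(t)=\int_{-\theta}^t\omega(\tau)e^{2is\tau}\,d\tau,\qquad G(w)=e^{-\epsilon w^2},\qquad \Phi=e^{(s+n)\bar w}U(t)G(w).
\]
Differentiation gives $2i\,\partial\Phi/\partial w=(f-g)\,e^{2nx}\omega$, where
\[
f=e^{(s-n)w}G(w),\qquad g=-2i\,e^{(s+n)\bar w-2nx}\,\frac{U(t)}{\omega(t)}\,G'(w).
\]

Let $k\in A^2(\Gamma)$. Its mean over the ball $\{|z|<\re\zeta\}$ is $k(\zeta,0)$, which is holomorphic in $w$ and lies in $L^2(S,e^{2nx})$. Since $I(s)=0$, the function $\Phi$ vanishes on both edges of $S$, and it has Gaussian decay in $x$. Integration by parts gives $\langle f-g,k\rangle=0$. Hence $\B_\Gamma g=f$.

Because $(s-n)p+2n=0$ and $\omega\approx1$,
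\[
\norm{g}_{L^p(\Gamma)}\lesssim\norm{G'}_{L^p(S)}\lesssim\sqrt\epsilon\,\norm{G}_{L^p(S)}\approx\sqrt\epsilon\,\norm f_{L^p(\Gamma)}.
\]
Let $\epsilon\to0$.
\end{proof}

\begin{lemma}\label{L:Smooth}
Let $K\subset\C^n$ be a bounded convex domain. There is a smoothly bounded convex domain $\Omega\subset\C^{n+1}$ such that $\B_\Omega$ is unbounded on $L^p$ whenever $\B_K$ is.
\end{lemma}

\begin{proof}
Write $\overline K=\bigcap_j\{\lambda_j\le0\}$ with countably many real affine functions $\lambda_j$. Let $\chi$ be a smooth convex function on $\R$ vanishing exactly on $(-\infty,0]$. If $c_j>0$ decreases fast enough, $\varphi=\sum c_j\,\chi\circ\lambda_j$ is smooth, convex, and vanishes exactly on $\overline K$. Then
\[
\Omega=\{(\tau,z)\in\C\times\C^n:|\tau-i|^2+\varphi(z)<1\}
\]
is smoothly bounded and convex. Replacing $\tau$ by $\epsilon\tau$ turns it into $\{\epsilon|\tau|^2+\varphi(z)/\epsilon<2\im\tau\}$, which converges to $\{\im\tau>0\}\times K$. The Bergman projection of a product is the tensor product of those of its factors, so Corollary \ref{C:Semi} finishes the proof.
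\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Irr}]
The dilates of the bounded domain $K=\Gamma\cap\{\re\zeta<1\}$ converge to $\Gamma$. By Corollary \ref{C:Semi}, Proposition \ref{P:Cone} also holds for $K$.

Take $n=2$ and $\theta=3\pi/8$. The function $\cos^2t\cos4t$ has integral $0$ over $(-\pi/2,\pi/2)$ and is positive for $\theta<|t|<\pi/2$. So $I(2)<0<I(0)$, and $I$ has a zero in $(0,2)$. This proves (1). Lemma \ref{L:Smooth}, applied to $K$ or to its product with a polydisc, proves (2).

Next take $\theta=n^{-1/2}$. As $n\to\infty$,
\[
\sqrt n\,I(\sigma\sqrt n)\longrightarrow\int_{-1}^1e^{-u^2}\cos(2\sigma u)\,du=\frac{\sin2\sigma}{e\sigma}+O(\sigma^{-2}).
\]
Fix $\sigma>0$ for which the limit is negative. For large $n$, $I$ then has a zero $s<\sigma\sqrt n$, and Lemma \ref{L:Smooth} gives (3). For the remaining $n$, statement (3) is empty once $C$ is large.

For (4), consider the following piece of a Hartogs triangle:
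\[
\Omega=\{(\zeta,z)\in\C\times\C^{n-1}:|\zeta-1|<1,\ |z|<|\zeta|\}.
\]
The projective map $(\zeta,z)\mapsto(1/\zeta,z/\zeta)$ carries $\Omega$ onto the product of a half-plane and a ball, so $\Omega$ is $\C$-convex. The map $(\zeta,z)\mapsto(\zeta-1,z/\zeta)$ carries it onto the product of a disc and a ball. Hence $B_\Omega(\cdot,(1,0))=c\,\zeta^{1-n}$ with $c>0$. This function is the projection of a radial bump centered at $(1,0)$, and it lies in $L^p(\Omega)$ only for $p<2n/(n-1)$. Duality gives the rest.
\end{proof}

\section{Regularity near $p=2$}\label{S:Near2}

The first lemma is a case of a theorem in \cite{BerCha00}. Its short proof is included.

\begin{lemma}\label{L:BC}
Let $\Omega$ be pseudoconvex and let $u\in C^2(\Omega)$ be plurisuperharmonic and bounded between positive constants. Then for $0<r<1$,
\[
\int_\Omega|\B g|^2u^{-r}\,dV\le\frac1{1-r}\int_\Omega|g|^2u^{-r}\,dV.
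\]
\end{lemma}

\begin{proof}
The function $\psi=-r\log u$ satisfies $i\partial\psi\wedge\dbar\psi\le r\,i\partial\dbar\psi$. Write $\norm\cdot_\pm$ for the norm of $L^2(e^{\pm\psi})$. Let $f=\B g$, and let $k$ be the projection of $fe^\psi$ onto $A^2(\Omega)$ in $L^2(e^{-\psi})$. By \eqref{E:Hor}, $\norm{fe^\psi-k}_-^2\le r\norm f_+^2$, so $\norm k_-^2\ge(1-r)\norm f_+^2$. On the other hand,
\[
\norm k_-^2=\int_\Omega f\bar k\,dV=\int_\Omega g\bar k\,dV\le\norm g_+\norm k_-.\qedhere
\]
\end{proof}

Set $\gamma_0=1$ if $\Omega$ is convex and $\gamma_0=\frac12$ if it is only $\C$-convex.

\begin{lemma}\label{L:Barrier}
Let $\Omega$ be bounded and $\C$-convex, $w\in\Omega$, and $q>2n/\gamma_0$. There is a smooth bounded plurisuperharmonic function $u_w\ge1$ on $\Omega$ with
\[
u_w\lesssim1\ \text{ on }w+\tfrac12E_w,\qquad\int_\Omega u_w^{-q}\,dV\lesssim|E_w|.
\]
The constants depend only on $n$ and $q$.
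\end{lemma}

\begin{proof}
Normalize $\Omega$ at $w$ and choose $\gamma<\gamma_0$ with $q\gamma>2n$. The image $G_j$ of $z_j$ is bounded and simply connected, contains the unit disc, and omits $-1$. Its Riemann map $\sigma_j$, with $\sigma_j(0)=0$, has $H^\gamma$ norm at most $C_\gamma$. For $\gamma<\frac12$ this is Prawitz's theorem on univalent functions, since $|\sigma_j'(0)|\le4$. In the convex case it holds for $\gamma<1$ because $\re\sigma_j>-1$. See \cite[Chapter 3]{Dur70}.

Thus $1+|z_j|^\gamma$ has a bounded harmonic majorant $h_j$ on $G_j$ with $h_j(0)\lesssim1$. Harnack's inequality gives $h_j\lesssim1$ for $|z_j|\le\frac12$. The geometric mean $u_w=\prod_jh_j(z_j)^{1/n}$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Cn}(1)]
By duality assume $p>2$. Let $s=p/(p-2)$ be the exponent conjugate to $p/2$. The hypothesis says that $s>2n/\gamma_0$. Fix $r<1$ with $q=rs>2n/\gamma_0$. Let $\eta\ge0$ be bounded with compact support in $\Omega$ and $\norm\eta_s=1$. It suffices to prove $\int|\B g|^2\eta\,dV\lesssim\norm g_p^2$.

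Cover the support of $\eta$ by finitely many sets $w_i+\frac14E_{w_i}$. For $w$ in the support, let $v_w=u_{w_i}$, where the $i$th set is the first containing $w$. By Lemma \ref{L:Normal}, $v_w\lesssim1$ on $w+\frac18E_w$ and $\int v_w^{-q}\,dV\lesssim|E_w|$. Define
\[
u(z)=\left(\int_\Omega\frac{\eta(w)^s}{|E_w|}\,v_w(z)^{-q}\,dV(w)\right)^{-1/q}.
\]
This is a power mean, with negative exponent, of finitely many $u_{w_i}$. Such a mean is concave and increasing in its arguments, so $u$ satisfies the hypotheses of Lemma \ref{L:BC}. Fubini's theorem gives $\norm{u^{-r}}_s\lesssim1$.

Let $S_z=\{w:z\in w+\frac18E_w\}$. By Lemma \ref{L:Normal}, $S_z\subset z+\frac14E_z$ and $|E_w|\approx|E_z|$ on $S_z$. H\"older's inequality therefore gives
\[
\int_{S_z}\frac{\eta(w)}{|E_w|}\,dV(w)\lesssim\left(\int_{S_z}\frac{\eta(w)^s}{|E_w|}\,dV(w)\right)^{1/s}\lesssim u(z)^{-r}.
\]
The value of $|\B g|^2$ at $w$ is at most its mean over $w+\frac18E_w$. Hence
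\[
\int_\Omega|\B g|^2\eta\,dV\lesssim\int_\Omega|\B g|^2u^{-r}\,dV\lesssim\int_\Omega|g|^2u^{-r}\,dV\lesssim\norm g_p^2.\qedhere
\]
\end{proof}

\section{Regularity in two variables}\label{S:C2}

Throughout this section $n=2$ and $0<a\le\frac1{16}$. On a convex domain $\Omega$ set
\[
h(z)=h_\Omega(z)=|E_z|^{-a}.
\]
An affine change of coordinates multiplies $h$ by a constant. The goal is an estimate of Forelli--Rudin type.

\begin{theorem}\label{T:FR}
If $\Omega\subset\C^2$ is bounded and convex with $C^1$ boundary, then
\[
\int_\Omega|B_\Omega(z,w)|\,h(w)\,dV(w)\lesssim h(z),\qquad z\in\Omega .
\]
\end{theorem}

Theorem \ref{T:C2}(1) follows from Schur's test with the function $|E_z|^{-b}$, where $b>0$ is so small that $bp$ and $bp/(p-1)$ are at most $\frac1{16}$.

\subsection{Null functions}
Let $\ct(\Omega)$ be the set of $k\in A^2(\Omega)$ with $\int h|k|\,dV<\infty$. Call $f\in\co(\Omega)$ \emph{null} if $|f|\lesssim h$ and $\int f\bar k\,dV=0$ for all $k\in\ct(\Omega)$. This notion is affinely invariant.

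\begin{lemma}\label{L:NullLimit}
Let $\Omega_j\to\Omega$, write $h_j=h_{\Omega_j}$, and let $\epsilon_j\to0$. Suppose $f_j\in\co(\Omega_j)$ satisfies $|f_j|\le h_j$ and
\[
\Big|\int f_j\bar k\,dV\Big|\le\epsilon_j\int h_j|k|\,dV,\qquad k\in\ct(\Omega_j).
\]
Then a subsequence of $f_j$ converges locally uniformly to a null function on $\Omega$.
\end{lemma}

\begin{proof}
Assume the domains are normalized. By Montel's theorem, a subsequence converges to some $f\in\co(\Omega)$ with $|f|\le h$. Let $\mu_t=\prod_i(1+t(1+z_i))^{-3}$ for $t>0$. Then $|\mu_t|\le1$, and for fixed $t$ the functions $h_j\mu_t$ are bounded in $L^2$ by \eqref{E:Integrable}. Hence $f_j\bar\mu_t\to f\bar\mu_t$ weakly in $L^2$.

Given $k\in\ct(\Omega)$, take $k_j$ from Lemma \ref{L:Approx}. The hypothesis, applied to $\mu_tk_j$, gives $\int f\,\overline{\mu_tk}\,dV=0$ in the limit. Let $t\to0$ and use dominated convergence.
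\end{proof}

\subsection{A Liouville theorem}
Call a convex domain \emph{rigid} if it has the form
\[
\Omega=\{(\zeta,z): z\in G,\ \im\zeta>\varphi(z)\},
\]
where $\varphi$ is a convex function on a convex open set $G\subset\C$, possibly all of $\C$. No smoothness is assumed. The \emph{height} of a point is $\im\zeta-\varphi(z)$.

For each $z_0\in G$ fix a complex affine function $l$ with $\re l\le\varphi$ and $\re l(z_0)=\varphi(z_0)$. Let $d(z_0)$ be the distance from $z_0$ to the boundary of the convex set $\{z\in G:\varphi-\re l<1\}$. It is finite, since $\Omega$ contains no complex line. Put
\[
\zeta'=\zeta-il(z),\qquad z'=e^{i\theta}(z-z_0)/d(z_0),
\]
with $\theta$ chosen so that this set lies in $\{\re z'<1\}$. These coordinates are said to be \emph{adapted} to $z_0$. In them the domain is rigid, with graphing function $\varphi'=\varphi-\re l$, and convexity gives
\begin{equation}\label{E:Adapted}
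\varphi'(0)=0,\qquad\varphi'<1\ \text{ for }|z'|<1,\qquad\varphi'\ge\max(0,\re z'-1).
\end{equation}
So in adapted coordinates $E_{(i,0)}$ lies between two fixed balls. In the original coordinates, this says that $h\approx d(z_0)^{-2a}$ at height $1$ over $z_0$.

\begin{proposition}\label{P:OneFrequency}
If $f=e^{i\zeta}F(z)$ is null on a rigid convex domain, then $F=0$.
\end{proposition}

\begin{proof}
Assume that the coordinates $(\zeta,z)$ are themselves adapted, so that $\varphi$ satisfies \eqref{E:Adapted}. At heights between $1$ and $2$, $|f|\approx|F|e^{-\varphi}$. Thus, in the coordinates adapted to any $z_0$, the bound $|f|\lesssim h$ and \eqref{E:Integrable} give
\begin{equation}\label{E:Fbound}
\sup_{|z'|\le1/2}|F|e^{-\varphi}\lesssim d(z_0)^{-2a},\qquad\int_{|z'|+\varphi'\le R}|F|e^{-\varphi}\,dV(z')\lesssim R^4d(z_0)^{-2a}
\end{equation}
for $R\ge1$, uniformly in $z_0$.

\emph{Step 1: orthogonality in one variable.} Let $\ck$ be the space of $\kappa\in\co(G)$ with $|\kappa|e^{-\varphi}=O\big((1+|z|+\varphi)^{-N}\big)$ for every $N$. The claim is that
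\begin{equation}\label{E:Orth}
\int_G\bar F\kappa\,e^{-2\varphi}\,dV=0,\qquad\kappa\in\ck .
\end{equation}
For $\frac12<r<1$ take $b\in C_c^\infty(r,2)$ with $b(1)=1$, and set
\[
k(\zeta,z)=\kappa(rz)\int b(t)e^{it\zeta}\,dt.
\]
The integral is $O\big(e^{-r\im\zeta}(1+|\zeta|)^{-N}\big)$ for $\im\zeta\ge0$, and $\varphi(rz)\le r\varphi(z)$. So $k$ decreases rapidly on $\Omega$, and $k\in\ct(\Omega)$. Integrating first in $\zeta$,
\[
0=\int_\Omega\bar fk\,dV=\pi\int_G\overline{F(z)}\,\kappa(rz)\,e^{-2\varphi}\,dV.
\]
Since $\varphi(rz)\le\varphi(z)$, the functions $\kappa(rz)$ satisfy the bounds defining $\ck$ uniformly in $r$. Let $r\to1$, using \eqref{E:Fbound} for domination.

\emph{Step 2: a potential for $F$.} Fix $b\in C_c^\infty(0,\frac12)$ with integral $1$. Given $z_0$, set
\[
\kappa_{z_0}(z)=e^{l(z)}\int b(t)e^{tz'}\,dt.
\]
The integral is $O\big(e^{\max(0,\re z')/2}(1+|z'|)^{-N}\big)$. By \eqref{E:Adapted},
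\begin{equation}\label{E:Peak}
|\kappa_{z_0}|e^{-\varphi}\le C_N\,e^{-\varphi'/2}(1+|z'|)^{-N},
\end{equation}
and the left side equals $1$ at $z_0$. In particular $\kappa_{z_0}\in\ck$. For $\kappa\in\ck$ and $z\in G$ let
\[
C_\kappa(z)=\frac1\pi\int_G\frac{\overline{F(\xi)}\,\kappa(\xi)\,e^{-2\varphi(\xi)}}{z-\xi}\,dV(\xi).
\]
If $\kappa_1,\kappa_2\in\ck$, then $\xi\mapsto\big(\kappa_1(z)\kappa_2(\xi)-\kappa_2(z)\kappa_1(\xi)\big)/(z-\xi)$ is in $\ck$. So \eqref{E:Orth} gives $\kappa_1C_{\kappa_2}=\kappa_2C_{\kappa_1}$. The elements of $\ck$ have no common zero, hence there is one continuous function $U$ on $G$ with $C_\kappa=\kappa U$ for all $\kappa\in\ck$. It satisfies
\begin{equation}\label{E:U}
U_{\bar z}=\bar Fe^{-2\varphi}.
\end{equation}
Put $v=e^\varphi|U|$. Taking $\kappa=\kappa_{z_0}$ gives $v(z_0)=|C_\kappa(z_0)|$, so \eqref{E:Fbound} and \eqref{E:Peak} yield
\begin{equation}\label{E:vbound}
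v\lesssim d^{\,1-2a}\quad\text{on }G.
\end{equation}

\emph{Step 3: a differential inequality.} The right side of \eqref{E:U} is locally Lipschitz. So $U$ is locally in $L^q_2$ for all $q<\infty$, and $U_{z\bar z}=-2\varphi_zU_{\bar z}$. On $\{v>0\}$ write $P=U_{\bar z}/U$, $Q=U_z/U$, and $S=(\log v)_z=\varphi_z+\frac12(Q+\bar P)$. There $\log v$ is locally Lipschitz and
\[
(\log v)_{z\bar z}=\varphi_{z\bar z}-\re\big(P(2\varphi_z+Q)\big)=\varphi_{z\bar z}+|P|^2-2\re(PS).
\]
Adding $|S|^2$ gives $v_{z\bar z}=v\,\big(\varphi_{z\bar z}+|S-\bar P|^2\big)$. Hence, as measures,
\begin{equation}\label{E:Kato}
\Delta v\ge v\,\Delta\varphi\quad\text{on }\{v>0\}.
\end{equation}

\emph{Step 4: a barrier.} The affine functions $\zeta$ and $\zeta-i(z-1)$ have positive imaginary part on $\Omega$. On $E_w$, the differential of each is therefore bounded in modulus by its imaginary part at $w$. If $w$ has height $1$ over $z$, then $E_w$ contains vectors whose second component has any modulus less than $d(z)$. Subtracting the two differentials gives
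\[
d(z)\le u(z):=2\varphi(z)-\re z+3.
\]
By \eqref{E:Adapted}, $u\ge2$, so $\Delta u=2\Delta\varphi\le u\,\Delta\varphi$.

For $\epsilon>0$ let $W=\max(v-\epsilon u,0)$. By \eqref{E:Kato}, $\Delta W\ge W\Delta\varphi\ge0$ on $\{W>0\}$. By \eqref{E:vbound}, $v\lesssim u^{1-2a}$, so $W$ is bounded. Also $d(z)\le\operatorname{dist}(z,bG)$, so $W$ vanishes near $bG$. Extended by zero, $W$ is a bounded subharmonic function on $\C$, hence a constant. If the constant were positive, then $G=\C$ and $\Delta\varphi=0$, so $\varphi$ would be affine. This contradicts \eqref{E:Adapted}. Thus $W=0$ for every $\epsilon$. So $U=0$, and $F=0$ by \eqref{E:U}.
\end{proof}

\begin{proposition}\label{P:Liouville}
A rigid convex domain carries no nonzero null function.
\end{proposition}

\begin{proof}
Let $h(y,z)$ be the value of $h$ at height $y$ over $z$. The sets $E_w$ increase with the height. For $y\ge1$, the set at height $y$ contains the disc of radius $y$ in the $\zeta$-axis, and by convexity it lies in $y$ times the set at height $1$. Hence
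\begin{equation}\label{E:hy}
\lim_{y\to\infty}h(y,z)=0,\qquad h(y,z)\ge\max(1,y)^{-4a}\,h(1,z).
\end{equation}

Suppose $f\ne0$ is null. For some $z$, the function $f(\cdot,z)$ is bounded and nonconstant on the half-plane of heights greater than $\frac12$. Its Fourier transform in $\re\zeta$ then has a point $t>0$ in its support. After a dilation of $\zeta$, assume $t=1$. Take Schwartz functions $\chi_j$ whose Fourier transforms are supported in $[1-\frac1j,1+\frac1j]$ and do not vanish at $1$, and let
\[
f_j(\zeta,z)=\int_\R\chi_j(x)f(\zeta-x,z)\,dx,\qquad j\ge2.
\]
These are nonzero null functions, because real translations of $\zeta$ preserve $h$. In the variable $\zeta$, the function $e^{-i\zeta}f_j$ is entire of exponential type at most $1/j$ and bounded on horizontal lines. So the supremum $M_j(y,z)$ of $|f_j|$ at height $y$ over $z$ satisfies $M_j(y,z)\lesssim e^{-y/2}M_j(1,z)$. By \eqref{E:hy}, there is a point $w_j$ of height $1$ at which $|f_j|/h\gtrsim\sup|f_j|/h$.

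Pass to adapted coordinates and translate $\re\zeta'$ so that $w_j=(i,0)$. Multiply $f_j$ by a constant so that $\sup|f_j|/h=1$ in these coordinates. By \eqref{E:Adapted} and Lemma \ref{L:NullLimit}, along a subsequence the domains converge to a rigid domain and $f_j$ converges to a null function $f_\infty$ with $f_\infty(i,0)\ne0$. The change of coordinates acts on each line $z=\text{constant}$ by a translation, so it does not affect the exponential type. Bernstein's inequality gives $\partial_\zeta(e^{-i\zeta}f_\infty)=0$. This contradicts Proposition \ref{P:OneFrequency}.
\end{proof}

\subsection{Blow-up}

\begin{proof}[Proof of Theorem \ref{T:FR}]
Exhaust $\Omega$ by an increasing sequence of smoothly bounded, strongly convex domains $\Omega_j$. Their Bergman kernels and the functions $h_j=h_{\Omega_j}$ converge pointwise to $B_\Omega$ and $h$. Suppose the estimate fails on $\Omega$. By Fatou's lemma, its best constants on $\Omega_j$ tend to infinity. So there are bounded, compactly supported functions $g_j$ on $\Omega_j$ with $|g_j|\le h_j$ and $\sup|\B_{\Omega_j}g_j|/h_j\to\infty$. Each supremum is finite, since $\B_{\Omega_j}g_j$ is bounded \cite{Ker72}. Dividing by it produces $f_j=\B_{\Omega_j}g_j$, points $w_j\in\Omega_j$, and $\epsilon_j\to0$ with
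\[
|g_j|\le\epsilon_jh_j,\qquad|f_j|\le h_j,\qquad|f_j(w_j)|\ge\tfrac12h_j(w_j).
\]
By \eqref{E:Integrable}, $\norm{f_j}_2\le\epsilon_j\norm{h_j}_2\to0$. So a subsequence of $w_j$ converges to a point $w_*\in b\Omega$.

Normalize $\Omega_j$ at $w_j$, and multiply $f_j$ and $g_j$ by the constant that multiplies $h_j$. Along a subsequence, the normalized domains converge to a domain $\Omega_*$. Since $\int f_j\bar k=\int g_j\bar k$ for $k\in A^2(\Omega_j)$, Lemma \ref{L:NullLimit} gives a null function on $\Omega_*$ that does not vanish at $0$. By Proposition \ref{P:Liouville}, it remains to show that $\Omega_*$ is rigid in suitable coordinates.

Return to the original coordinates. Let $\delta_j$ be the distance from $w_j$ to $b\Omega_j$, and $\nu_j$ the inner unit normal at a nearest boundary point. The vector $\delta_j\nu_j$ lies on the boundary of $E_{w_j}$. So, along a subsequence, its normalized images converge to a vector $e\ne0$.

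Fix $t\in\C$ with $\re t\ge0$. Suppose the segment from $w_j$ to $w_j+t\delta_j\nu_j$ meets $b\Omega_j$ at a point $w_j+t_j\delta_j\nu_j$, with inner normal $\nu_j'$. The supporting hyperplane there is at distance at least $\delta_j$ from $w_j$, which means
\[
-\re\big(t_j\langle\nu_j,\nu_j'\rangle\big)\ge1.
\]
A limit of supporting hyperplanes at points tending to $w_*$ supports $\Omega$ at $w_*$. There is only one such hyperplane, because $b\Omega$ is $C^1$. Hence $\langle\nu_j,\nu_j'\rangle\to1$, and the inequality is impossible for large $j$.

Thus the closure of $\Omega_*$ contains the half-plane $\{te:\re t\ge0\}$. By convexity, $\Omega_*+te\subset\Omega_*$ for $\re t\ge0$. In linear coordinates with $e=(i,0)$, the domain $\Omega_*$ is rigid.
\end{proof}

\section{Sobolev regularity}\label{S:Sobolev}

The next theorem, together with Sections \ref{S:Near2} and \ref{S:C2}, proves Theorems \ref{T:C2}(2) and \ref{T:Cn}(2).

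\begin{theorem}\label{T:Sobolev}
Let $\Omega\subset\C^n$ be a smoothly bounded convex domain, and suppose $\B$ is bounded on $L^{p_0}(\Omega)$ for some $p_0>2$. Then $\B$ is bounded on $L^p_k(\Omega)$ for all $k$ and all $p$ with $\frac{p_0}{p_0-1}<p<p_0$.
\end{theorem}

Assume $0\in\Omega$, let $m$ be the Minkowski functional, and let $D=\sum z_j\,\partial/\partial z_j$. Then $\re Dm=m/2$. Choose $q\in C^\infty(\overline\Omega)$ equal to $Dm/\overline{Dm}$ near $b\Omega$. The following lemma is related to the results of \cite{CucSah09} on Hankel operators.

\begin{lemma}\label{L:Hankel}
Under the hypotheses of Theorem \ref{T:Sobolev}, the operator $\bm H_k=(I-\B)\,\bar q^{\,k}\,\B$ is compact on $L^p(\Omega)$.
\end{lemma}

\begin{proof}
Let $L(v)=\sum m_{j\bar l}v_j\bar v_l$. The real Hessian of $m$ is nonnegative, and $4L(v)=\nabla^2m(v,v)+\nabla^2m(iv,iv)$. So the derivative of $\nabla m$ in the direction $v$ is $O(L(v)^{1/2})$ near $b\Omega$. Differentiating $Dm=\sum z_jm_j$ shows that
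\[
|dq(v)|^2+|dq(iv)|^2\lesssim L(v)+|\partial m(v)|^2\quad\text{near }b\Omega.
\]
Let $\tilde m$ be a smooth convex function equal to $m$ near $b\Omega$. For small $\tau>0$, set $\psi=|z|^2+e^{(\tilde m-1)/\tau}$. This weight is bounded independently of $\tau$. Its complex Hessian is at least $|v|^2$ everywhere, and is $\gtrsim\tau^{-1}\big(L(v)+|\partial m(v)|^2\big)$ where $m>1-\tau$. For $F\in A^2(\Omega)$, apply \eqref{E:Hor} to the form $F\,\dbar(\bar q^{\,k})$. The result is
\[
\norm{\bm H_kF}_2^2\lesssim\tau\norm F_2^2+\int_{m\le1-\tau}|F|^2\,dV.
\]
Hence $\bm H_k$ is compact on $L^2$. It is bounded on $L^{p_0}$ and on the dual of that space, so it is compact on $L^p$ by Krasnosel'skii's interpolation theorem \cite{Kra60}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Sobolev}]
Let $g\in C^\infty(\overline\Omega)$. Then $f=\B g\in C^\infty(\overline\Omega)$ by \cite{BoaStr91}. By density and induction on $k$, it suffices to prove
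\begin{equation}\label{E:Apriori}
\norm f_{L^p_k}\lesssim\norm g_{L^p_k}+\norm f_{L^p_{k-1}}.
\end{equation}

For holomorphic $F$, $\partial_jF(z)=\int_0^1(\partial_jDF)(tz)\,dt$. Hardy's inequality along rays, followed by the Cauchy estimates, gives
\[
\norm{\nabla F}_p\lesssim\norm{(1-m)\nabla DF}_p\lesssim\norm{DF}_p.
\]
Repeated use of this shows that $\norm f_{L^p_k}\lesssim\norm{D^kf}_p+\norm f_{L^p_{k-1}}$. Only $D^kf$ needs to be estimated.

The vector field $X=D-q\bar D$ is tangent to $b\Omega$, so it can be integrated by parts without a boundary term. Its adjoint is $X^*=\bar qD-\bar D+c$ for a smooth function $c$. If $F$ is holomorphic near $\overline\Omega$, then $X^kF=D^kF$ is holomorphic, and
\[
\langle(X^*)^k(f-g),F\rangle=\langle f-g,D^kF\rangle=0.
\]
Such $F$ are dense in $A^2(\Omega)$, so $\B(X^*)^kf=\B(X^*)^kg$. Since $f$ is holomorphic, $(X^*)^kf-\bar q^{\,k}D^kf$ involves only derivatives of $f$ of order less than $k$. Therefore
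\[
\norm{\B(\bar q^{\,k}D^kf)}_p\lesssim\norm g_{L^p_k}+\norm f_{L^p_{k-1}}.
\]
Because $|q|=1$ near $b\Omega$,
\[
\norm{D^kf}_p\lesssim\norm{\B(\bar q^{\,k}D^kf)}_p+\norm{\bm H_kD^kf}_p+\norm f_p.
\]
Fix a closed ball $K\subset\Omega$. A sequence of holomorphic functions that is bounded in $L^p(\Omega)$ and tends to $0$ on $K$ tends to $0$ weakly. So by Lemma \ref{L:Hankel}, for every $\epsilon>0$ there is $C_\epsilon$ with
\[
\norm{\bm H_kD^kf}_p\le\epsilon\norm{D^kf}_p+C_\epsilon\norm{D^kf}_{L^p(K)}.
\]
The last norm is $\lesssim\norm f_p$. Taking $\epsilon$ small proves \eqref{E:Apriori}.
\end{proof}

\end{document}
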